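\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}
\newtheorem{Lm}{Lemma}
\newtheorem{Prop}[Lm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}{Definition}
\newtheorem{Rk}{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\ev}{\mathbf e}
\newcommand{\g}{\mathfrak g}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\sgn}{sgn}

\title[Arnold diffusion across any energy interval]{Arnold Diffusion across Any Energy Interval in a Restricted Planar Four-Body Problem}
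\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study a massless asteroid attracted by the Sun, Jupiter and a distant planet. For every sufficiently small mass ratio, we prove that its energy can cross any prescribed interval, and we find the optimal order of the diffusion time. This removes the transversality assumption and the restriction on the energy from a theorem of Xue. For an arbitrary mass ratio, we obtain diffusion at the optimal speed outside a bounded window of energies. The results include the elliptic restricted three-body problem with small eccentricity. No numerical computation is used.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns a massless asteroid which moves in a plane with the Sun, Jupiter and a distant planet (S-J-P). Their masses are $1-\mu$, $\mu$ and $\delta$, where $0<\mu\le 1/2$ and $0\le\delta\le1$. If the orbit of Jupiter is nearly circular, the system is a time-dependent perturbation of the restricted planar circular three-body problem (RPC3BP). We ask how far, and how fast, the energy of the asteroid can drift.

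Xue \cite{X} considered quasi-periodic S-J-P motions in which the planet follows a nearly elliptic orbit of frequency $\eps$; they are recalled in Section \ref{ss:ecc}. He assumed that, on some energy interval, the Lyapunov orbits around $L_1$ and $L_2$ are small and have transversal heteroclinic connections. For small $\mu$, his theorem gives orbits whose energy $H_{A,rot}$, taken in the frame rotating with Jupiter, crosses almost all of this interval in time $O(\delta^{-1}\eps^{-1/3})$. The assumption is left open in \cite{X}, and the interval shrinks to the point $-3/2$ as $\mu\to0$. Our main result has neither limitation.

\begin{Thm}\label{T1}
There is $\mu_0>0$ such that the following holds for all $0<\mu<\mu_0$ and all real $h_-<h_+$. In the four-body problem of \cite{X}, for small $\eps$ and $0<\delta=O(\eps^3)$, the asteroid has an orbit with
\[
H_{A,rot}|_{t=0}=h_-,\qquad H_{A,rot}|_{t=t_1}=h_+,\qquad 0<t_1\le \frac{C}{\delta\eps^{1/3}} .
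\]
Up to time $t_1$ it stays in a compact collision-free set $\cK$ of the phase space. Neither $C$ nor $\cK$ depends on $\eps,\delta$. The time is optimal: an orbit going from $h_-$ to $h_+$ inside any fixed compact collision-free set needs time at least $c/(\delta\eps^{1/3})$.
\end{Thm}

We deduce it from a theorem which requires no recurrence of the S-J-P motion. Identify the plane with $\mathbb C$. Let $\xi$ be the vector from the Sun to Jupiter, turning counterclockwise. Let $a,\ev,s$ be its osculating semimajor axis, eccentricity vector and mean longitude. Let $Q$ and $q$ be the positions of the planet and the asteroid relative to the barycenter of the Sun and Jupiter. In the variables $x=a^{-1}e^{-is}q$, $p=a^{1/2}e^{-is}\dot q$, the energy of the RPC3BP is
\[
H_0=\frac{|p|^2}2-\Im(\bar xp)-U(x,1),\qquad
U(q,\xi)=\frac{1-\mu}{|q+\mu\xi|}+\frac{\mu}{|q-(1-\mu)\xi|}.
\]
An S-J-P motion is called \emph{$\kappa$-hierarchical} if $|a-1|$, $|\ev|$, $1/|Q|$ and $|\dot Q|/|Q|$ are at most $\kappa$ for all $t\ge0$. Put
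\[
\eta=\delta/|Q|^3,\qquad \sigma=|\ev|+\eta .
\]

\begin{Thm}\label{T2}
There are $\mu_0>0$ and a function $h_*:(0,1/2]\to(0,\infty)$ with the following property. Let $I$ be a compact interval, and suppose that
\[
\text{\rm(i) } \mu<\mu_0,\qquad\text{or}\qquad \text{\rm(ii) } |h|>h_*(\mu)\text{ for all }h\in I.
\]
Then there are $\kappa,C>0$ and a compact collision-free set $\cK$ such that, for every $\kappa$-hierarchical motion with $\int_0^\infty\sigma\,dt=\infty$ and all $h_0,h_1\in I$, the asteroid has an orbit segment in $\cK$ with
\[
H_0|_{t=0}=h_0,\qquad H_0|_{t=t_1}=h_1,\qquad \int_0^{t_1}\sigma\,dt\le C.
\]
Conversely, $|\dot H_0|=O(\sigma)$ on every fixed compact collision-free set when $\kappa$ is small.
\end{Thm}

\begin{Rk}\leavevmode
\begin{itemize}
\item The case $\delta=0$ is the elliptic restricted problem with eccentricity $e=|\ev|$. For all small $e>0$, the energy crosses $I$ in the optimal time $O(1/e)$.
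\item We do not verify the assumption of \cite{X}; our orbits do not need it. See \cite{WZ,MM} for computer-assisted results on such connections at particular parameters.
\item For $\mu\ge\mu_0$, the bounded window $|h|\le h_*(\mu)$ remains open.
\end{itemize}
\end{Rk}

Our asteroid moves like a comet. It makes long, but bounded, excursions, and at each return it follows one of two orbits homoclinic to infinity. One of them is repeated until the axis of the comet points in a favorable direction. Energy is then gained either along the other one, from the eccentricity of Jupiter, or on a longer excursion, from the tide of the planet. Choosing between two motions in order to gain energy is the idea of Gelfreich--Turaev \cite{GT} and de la Llave used in \cite{X}. Here the forcing is not slow in the rotating frame, so we do not freeze the time.

The closest earlier results concern the elliptic problem. Delshams, Kaloshin, de la Rosa and Seara \cite{DKRS} combined two homoclinic channels at infinity to obtain a large drift for very small $\mu$. Guardia, Paradela and Seara \cite{GPS} extended this to all $\mu<1/2$. We borrow their geometry. Their theorems concern large angular momentum and give no bound on the time. Hu and Wu \cite{HW} construct horseshoes at large angular momentum for all masses and eccentricities, and announce unbounded growth of the angular momentum. Bolotin \cite{B} obtained drift along near-collision orbits, with $\mu$ small compared with the eccentricity. Drift with time estimates was proved with computer assistance, on short energy intervals, by Capi\'nski and Gidea \cite{CG,CG2}, the second paper treating the full three-body problem. It was obtained near the $3:1$ resonance, under numerically checked hypotheses, by Guardia, Kaloshin, Mart\'in and Rold\'an \cite{GKMR}. The main new point here is that we verify the nondegeneracy condition at \emph{every} energy, including those at which the comet crosses the orbit of Jupiter or reverses its sense of rotation.

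Section \ref{s:conf} describes the perturbation. Section \ref{s:inf} studies the RPC3BP near infinity and states the nondegeneracy condition. Section \ref{s:mech} shows that it implies diffusion. The condition is verified for small $\mu$ in Section \ref{s:small} and for large $|h|$ in Section \ref{s:large}, which ends with the proofs of the theorems. Formulas for the two-body problem are collected in the appendix.

\section{The configuration of the four bodies}\label{s:conf}

With $f_P(z)=(Q-z)/|Q-z|^3$, Newton's equations read
\begin{equation}\label{newton}
\begin{aligned}
\ddot\xi&=-\xi/|\xi|^3+\delta\big[f_P((1-\mu)\xi)-f_P(-\mu\xi)\big],\qquad \ddot Q=(1+\delta)\nabla U(Q,\xi),\\
\ddot q&=\nabla U(q,\xi)+\delta\big[f_P(q)-(1-\mu)f_P(-\mu\xi)-\mu f_P((1-\mu)\xi)\big].
\end{aligned}
\end{equation}
Write $x=re^{i\ph}$, and let $y,\Theta$ be the momenta conjugate to $r,\ph$. The polar angle of $q$ is $\theta=\ph+s$; that of $Q$ is denoted by $\theta_P$. Put $\nu=\mu(1-\mu)$. For large $r$,
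\begin{equation}\label{V}
V:=U(x,1)-\frac1r=\nu\frac{1+3\cos2\ph}{4r^3}+\nu(1-2\mu)\frac{3\cos\ph+5\cos3\ph}{8r^4}+O(\nu r^{-5}).
\end{equation}
Define $U_1=(\partial_\xi-3\partial_{\bar\xi})U(x,\xi)|_{\xi=1}$. Since $U(cx,c\xi)=U(x,\xi)/|c|$ for complex $c$,
\begin{equation}\label{U1}
U_1=U+rU_r+2iU_\ph=\frac{\nu}{r^3}\Big(-\frac12+\frac34e^{-2i\ph}-\frac94e^{2i\ph}\Big)+O(\nu r^{-4}).
\end{equation}

\subsection{The energy of the asteroid}

\begin{Lm}\label{energy}
Take $s$ as time, fix a compact collision-free set, and let $\kappa\to0$. The vector field of $(x,p)$ differs from that of $H_0$ by $O(\sigma)$, together with its first derivatives in $(x,p,s)$. Moreover,
\begin{equation}\label{dH}
\frac{d}{ds}\Big[H_0-\Re(\bar\ev e^{is}U_1)\Big]
=\Im(\bar\ev e^{is}U_1)+\frac32\eta r^2\sin2(\theta-\theta_P)+\eta B+o(\sigma).
\end{equation}
Here $|B|\le C(1+r)$, where $C$ depends only on upper bounds for $|p|,|\Theta|$ and a lower bound for the distance to the Sun and Jupiter.
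\end{Lm}

\begin{proof}
By \eqref{newton}, the quantities $\dot a$, $\dot\ev$, $\dot s-a^{-3/2}$ and their derivatives are $O(\eta)$. The last term of $\ddot q$ is $f=\frac\eta2(q+3e^{2i\theta_P}\bar q)+o(\eta)$. Hence
\[
\frac{dx}{ds}=(1+b_1)p-ix+b_2x,\qquad
\frac{dp}{ds}=(1+b_1)\nabla U(x,\hat\xi)-ip-\frac{b_2}2p+e^{-is}f+o(\eta),
\]
where $b_1,b_2=O(\eta)$ are real and
$\hat\xi=a^{-1}e^{-is}\xi=1+\frac12\bar\ev e^{is}-\frac32\ev e^{-is}+O(|\ev|^2)$.
This proves the first claim. It also gives
$U(x,\hat\xi)=U(x,1)+\Re(\bar\ev e^{is}U_1)+O(|\ev|^2)$, and the explicit dependence on $s$ produces the first term of \eqref{dH}. The second term is minus the torque of $f$. The work of $f$ and the terms containing $b_1,b_2,\dot\ev$ make up $\eta B$.
\end{proof}

\subsection{The eccentricity of Jupiter}\label{ss:ecc}
The S-J-P motions of \cite{X} are periodic up to a rotation:
\[
(\xi,Q)(t+T_P)=e^{i\chi}(\xi,Q)(t).
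\]
As $\eps\to0$, they satisfy $a\to1$ and $\ev\to0$ uniformly, and $\eps T_P\to2\pi k$ for a fixed integer $k\ge1$. Over one period, $\eps^{2/3}Q(t/\eps)$ is $o(1)$-close in $C^1$ to a Kepler orbit with semimajor axis $1$ and fixed eccentricity $e_P\in(0,1)$. We use only these properties, and Theorem \ref{T1} holds for every family which has them. Such motions are $\kappa$-hierarchical for small $\eps$. The next lemma computes the forced eccentricity of classical secular theory \cite{MD}.

\begin{Lm}\label{forced}
Fix $0<\mu<1/2$ and let $0<\delta=O(\eps^3)$. Then, uniformly in time,
\[
|\ev|=\Big(\frac{5(1-2\mu)e_P}{4\nu\sqrt{1-e_P^2}}+o(1)\Big)\delta\eps^{1/3}.
\]
Since $\eta=O(\delta\eps^2)$, we have $\sigma\asymp\delta\eps^{1/3}$.
\end{Lm}

\begin{proof}
Let $\ev_P$ and $\Theta_P$ be the initial eccentricity vector and angular momentum of $Q$, so that $\Theta_P^2\sim(1-e_P^2)\eps^{-2/3}$. Over one period $\ev_P$ is multiplied by $e^{i\chi}$. The precession formula \eqref{prec} gives
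\begin{equation}\label{chi}
|e^{i\chi}-1|=\big(\tfrac32\pi k+o(1)\big)\nu\Theta_P^{-4}\asymp\eps^{4/3}.
\end{equation}

The force perturbing $\xi$ is the gradient of
\[
\delta|\xi|^2|Q|^{-3}P_2(\cos\gamma)+\delta(1-2\mu)|\xi|^3|Q|^{-4}P_3(\cos\gamma)+O(\delta|Q|^{-5}),
\]
where $P_j$ are the Legendre polynomials and $\gamma=\arg(\xi/Q)$. Write \eqref{gauss} as $\dot\ev=\Phi(a,\ev,s,Q)$. On the unit circular orbit, $\Phi=(2f_\theta-if_r)\xi$ in terms of the polar components of the force. There the $P_2$ term has zero mean in $s$, and only the part $\frac38\cos\gamma$ of $P_3$ contributes to the mean. Thus
\[
\langle\Phi\rangle=-\tfrac{15}{16}i(1-2\mu)\delta\,Q/|Q|^5+o(\delta\eps^{8/3})+O(\delta\eps^2|\ev|).
\]
Let $\Psi=O(\delta\eps^2)$ be the zero-mean solution of $a^{-3/2}\partial_s\Psi=\Phi-\langle\Phi\rangle$. Then $\tilde\ev=\ev-\Psi$ has derivative $\langle\Phi\rangle+O(\delta\eps^3)$. Since $\Psi$ commutes with rotations, $\tilde\ev(T_P)=e^{i\chi}\tilde\ev(0)$. Put $e_*=\max|\ev|$. By \eqref{conic},
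\[
(e^{i\chi}-1)\tilde\ev(0)=-\tfrac{15}{8}\pi ik(1-2\mu)\delta\,\ev_P|\Theta_P|^{-5}+o(\delta\eps^{5/3})+O(\delta\eps e_*).
\]
Also $|\ev(t)-\tilde\ev(0)|=O(\delta\eps^{5/3}+\delta\eps e_*)$ on $[0,T_P]$. Divide by \eqref{chi}. The terms with $e_*$ are absorbed because $\delta\eps^{-1/3}\to0$.
\end{proof}

\section{Orbits homoclinic to infinity in the RPC3BP}\label{s:inf}

The flow of $H_0$, with time $s$, is reversed by the reflection $(r,y,\ph,\Theta)\mapsto(r,-y,-\ph,\Theta)$. Let the energy $h$ range over a compact interval, let $\mu\in[0,1/2]$, and fix a large $R$. For $r\ge R$ and $|y|\le1$ we use the bounded solution $\Theta$ of $H_0=h$. Put $\Sigma^\pm=\{r=R,\ 0<\pm y<1\}$. The following lemma is a version of results of McGehee \cite{Mc} and Moser \cite{Mo}; see also \cite{LS}. We prove it because we need the dependence on parameters.

\begin{Lm}\label{exc}
{\rm(a)} For each $\ph_0$, exactly one orbit leaves $\Sigma^+$ at the angle $\ph_0$, stays in $r>R$, and has $r\to\infty$, $y\to0$. Its initial momentum $y^\infty(\ph_0)$ and the total increment $\vartheta(\ph_0)$ of $\theta$ along it are smooth in $(\ph_0,h,\mu)$. On $\Sigma^\pm$ put
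\[
v=y\mp y^\infty(\pm\ph),\qquad \alpha=\theta\pm\vartheta(\pm\ph).
\]

{\rm(b)} For bounded $\ph_0,\ph_1$ and a large integer $N$, exactly one orbit, called an excursion with $N$ turns, goes through $r>R$ from $\Sigma^+$ at the angle $\ph_0$ to $\Sigma^-$ at the angle $\ph_1-2\pi N$. This boundary value problem is nondegenerate. As $N\to\infty$, the end values satisfy
\[
v_0,\ v_1,\ \alpha_1-\alpha_0\longrightarrow0\quad\text{in $C^\infty$, as functions of }(\ph_0,\ph_1,h,\mu).
\]

{\rm(c)} On all these orbits, $\int_{r\ge R'}r^{-2}ds\le C/\sqrt{R'}$ for $R'\ge R$.
\end{Lm}

\begin{proof}
Since $d\ph/ds=-1+\Theta/r^2$, we can use $u=\ph_0-\ph$ as the independent variable. Then $\theta'=\Theta/(r^2-\Theta)$ and
\[
r''=-r^{-2}+r^{-3}f(1/r,r',\ph_0-u,h,\mu)
\]
with $f$ smooth. So $\frac12r^{-2}\le-r''\le2r^{-2}$. The orbits in question therefore have $r'^2\le4/r$, and integrating $r''$ gives (c).

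The difference $z$ of two such solutions satisfies $z''=a_0z+a_1z'$, with $a_0>0$ and $a_1$ integrable. If $z(0)=0$ and $z'(0)>0$, then $z'$ stays above a positive constant. This gives uniqueness in (a) and (b). Applied to the variational equation, it gives nondegeneracy, and hence smoothness in (b).

Increase $r'(0)$ from $0$. The value $\Lambda$ of $u$ at the return to $r=R$ starts from $0$ and is continuous while finite. There is no return for $r'(0)=1/2$. So $\Lambda$ takes all positive values, which proves existence in (b).

A derivative $z$ of $r(u)$, of any order, with respect to $(\ph_0,\Lambda,h,\mu)$ satisfies
\[
z''=a_0z+a_1z'+a_2,\qquad r^{-3}\le a_0\le3r^{-3},\quad a_1=O(r^{-3}).
\]
By induction on the order, $a_2=O(r^{-3})$ and the boundary values of $z$ are bounded. The maximum principle bounds $z$ uniformly in $\Lambda$, and the equation then bounds its $u$-derivatives. By (c), the derivatives of $\int\theta'du$ are also bounded.

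A limit of excursions as $\Lambda\to\infty$ is concave and at least $R$ on $[0,\infty)$. Since $r''\le-\frac12r^{-2}$ and $r'^2\le4/r$, it is the orbit in (a). By reflection, the other end converges too, and (c) gives the convergence of $\int\theta'du$. The bounds on the derivatives improve all this to convergence in $C^\infty$.
\end{proof}

The orbits in (a) form a surface $W^s$ in the energy level, and their reflections form $W^u$. A \emph{homoclinic orbit} is a collision-free orbit in $W^u\cap W^s$. Transversality is understood within the energy level. Along a homoclinic orbit $\theta$ has limits $\alpha_\pm$ as $s\to\pm\infty$, and we set
\[
\Delta=\alpha_+-\alpha_-\pmod{2\pi},\qquad M=e^{-i\alpha_-}\int_{-\infty}^{\infty}e^{is}U_1\,ds .
\]
These numbers do not depend on the origin of time.

\begin{Def}
The pair $(\mu,h)$ is \emph{nondegenerate} if the level $H_0=h$ contains two transversal homoclinic orbits with
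\begin{equation}\label{ND}
0<|\Delta_1|<\pi/4,\qquad M_2(e^{i\Delta_1}-1)\ne M_1(e^{i\Delta_2}-1).
\end{equation}
\end{Def}

This is an open condition in $h$. It is a first-order form of the condition that two maps have no common invariant curve, which goes back to Moeckel \cite{Moe} and is used in \cite{GPS}.

\section{The diffusion mechanism}\label{s:mech}

\begin{Prop}\label{mech}
If $(\mu,h)$ is nondegenerate for all $h\in I$, then the conclusion of Theorem \ref{T2} holds for $\mu$ and $I$.
\end{Prop}

We follow curves under the flow, in the spirit of the cone conditions of \cite{CG}. Let the energy and the time vary on $\Sigma^\pm$. Then $(\ph,v,h,\alpha)$ are coordinates, where $h=H_0$ and $\alpha\in\mathbb R$ records the time. Adding $2\pi$ to both $\ph$ and $\alpha$ changes neither the point nor the time. A curve in $\Sigma^-$ is \emph{$\gamma$-flat} if it is a graph $\ph\mapsto(v,h,\alpha)$ over $|\ph|\le2\pi$ with $|v|,|v'|,|h'|,|\alpha'|\le\gamma$.

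\begin{Lm}\label{step}
Consider a continuous family of transversal homoclinic orbits over a compact energy interval. Choose $\gamma$ small, then $N$ large, then $\kappa$ small. In the four-body problem, every $\gamma$-flat curve with energies in this interval contains an arc which follows the homoclinic orbit within $O(\gamma)$ up to its last crossing of $\Sigma^+$, makes an excursion with $N$ turns, and returns as a $\gamma$-flat curve.
\end{Lm}

\begin{proof}
Let the homoclinic orbit first meet $\Sigma^-$ at $\ph_*\in[-\pi,\pi]$. Denote by $(\ph_0,\tilde v,h_0,\alpha_0)(\ph)$ the image of the curve under the passage to $\Sigma^+$ along this orbit. By transversality and Lemma \ref{energy}, there is $c>0$, independent of $\gamma$, such that on $|\ph-\ph_*|\le c$ these functions have bounded derivatives and $|\tilde v'|\ge c$. Also $\tilde v(\ph_*)=O(\gamma)$.

For fixed $N$ and small $\kappa$, the excursions of Lemma \ref{exc} persist by the implicit function theorem, uniformly in the starting time. They are parametrized by $(\ph_0,\ph_1,h_0,\alpha_0)$. The functions $v_0$, $v_1$, $h_1-h_0$, $\alpha_1-\alpha_0$ have $C^1$ norm at most $\gamma'$, which we can make much smaller than $\gamma$. For each $|\ph_1|\le2\pi$, the equation $\tilde v=v_0$ thus has a unique solution $\ph=\ph_*+O(\gamma)$, and $d\ph/d\ph_1=O(\gamma')$. The end points form a $\gamma$-flat curve.
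\end{proof}

\begin{proof}[Proof of Proposition \ref{mech}]
Cover $I$ by the interiors of finitely many compact intervals, over each of which two families of homoclinic orbits satisfy \eqref{ND}. We treat $h_1>h_0$. The other case follows by reversing the sign of the desired gain below.

For a word $w=j_1\dots j_n$ in the letters $1,2$, put
\[
d_k=\Delta_{j_1}+\dots+\Delta_{j_k},\qquad M_w=\sum_{k=1}^ne^{id_{k-1}}M_{j_k}.
\]
With $b=M_1/(e^{i\Delta_1}-1)$ and $\hat M=M_2-b(e^{i\Delta_2}-1)\neq0$, we have
\[
M_w=b(e^{id_n}-1)+\hat M\sum_{k:\,j_k=2}e^{id_{k-1}}.
\]
Repeating the letter $1$ a bounded number of times brings $d_k$ within $\pi/8$ of any given angle. So, given $C_0$, there is $n_0$ with two properties. For every $|\zeta|=1$, some word of length at most $n_0$ has $\Im(\zeta M_w)\ge C_0+3$. For every angle, some nonempty word of length at most $n_0$ has $d_n$ within $\pi/8$ of it.

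Apply Lemma \ref{step} successively along a word of length at most $n_0$. We call the resulting orbit segments a \emph{block}. They approximate the chain of homoclinic orbits, with the first incoming tail in $r\ge R$ removed and another incoming tail added at the end. By Lemma \ref{exc}(b),(c), a block changes $\alpha$ by $d_n$ modulo $2\pi$, up to an arbitrarily small error, and
\[
\Big|\int e^{is}U_1\,ds-e^{i\alpha}M_w\Big|+2\max_{r=R}|U_1|\le C_0 .
\]
Here $C_0$ can be fixed before $n_0$, provided that $\gamma$ and $N$ are chosen afterwards. Fix them. Below, $\ev,\eta,\sigma,\theta_P,\alpha$ are evaluated at one point of the flat curve from which the block starts. Recall that $\dot\ev=O(\eta)$, $\dot\eta=O(\kappa\eta)$ and $\dot\theta_P=O(\kappa)$.

\emph{Case $\eta\le c_0|\ev|$.} Choose the word for $\zeta=e^{i\alpha}\bar\ev/|\ev|$. By \eqref{dH}, the block raises the energy by at least $3|\ev|-C(N)\eta-o(\sigma)$. We fix $c_0>0$ so small that this is at least $\sigma$.

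\emph{Case $\eta>c_0|\ev|$.} Choose a word for which $\alpha+d_n$ is within $\pi/8$ of $\theta_P+\pi/4$, and give its last excursion $N'\ge N$ turns. By Lemma \ref{exc}(c), on that excursion $\sin2(\theta-\theta_P)\ge1/2$ whenever $r$ exceeds a constant independent of $N'$. By \eqref{dH}, the gain over the block is at least
\[
\eta\int\Big(\frac34r^2-C(1+r)\Big)ds-C\eta-o(\eta),
\]
where the integral is over the last excursion and $C$ does not depend on $N'$. As $N'\to\infty$, the duration of the excursion tends to infinity, while the time it spends in any bounded region stays bounded. So the integral tends to infinity. Fix $N'$ for which the gain is at least $\sigma$, and finally fix $\kappa$.

To start, take the flat curve $v=0$, $h=h_0$, $\alpha=\mathrm{const}$, placed a bounded time after $t=0$. Carry its points back to time $0$ by the flow of $H_0$. This gives initial data of energy $h_0$, which the true flow takes to a $\gamma$-flat curve. Apply blocks one after another until some orbit reaches the energy $h_1$. They select nested arcs of initial data, and all these orbits stay in a fixed compact collision-free set. Blocks have bounded duration, and $\sigma$ changes by a bounded factor during each of them. So each block gains at least $c\int\sigma\,dt$. As $\int_0^\infty\sigma\,dt=\infty$, the level $h_1$ is reached, and $\int_0^{t_1}\sigma\,dt\le C$. The converse statement is contained in Lemma \ref{energy}.
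\end{proof}

\section{Verification of nondegeneracy for small mass ratio}\label{s:small}

\begin{Prop}\label{small}
For each compact interval $I$ there is $\mu_I>0$ such that $(\mu,h)$ is nondegenerate for $0<\mu<\mu_I$ and $h\in I$.
\end{Prop}

\subsection{The Melnikov integrals}
Put $G=-h$ and
\begin{equation}\label{parab}
z_\pm=G\pm i\tau,\qquad r=\frac{z_+z_-}2,\qquad T=\frac{G^2\tau}2+\frac{\tau^3}6,\qquad A_\pm=\frac{z_\pm^2}2e^{\mp iT}.
\end{equation}
For $\mu=0$, the parabolic orbit which has $\ph=\psi$ at the perihelion is
\[
x=Z:=\lambda A_+,\qquad \bar x=W:=A_-/\lambda,\qquad \lambda=e^{i\psi},\qquad ds=dT=r\,d\tau .
\]
On it $e^{is-i\alpha_-}=-z_+^2/(2Z)$. It meets Jupiter for at most two phases $\psi$. By an \emph{arc} we mean an open interval of other phases. Let $K=r/|x-1|=r((Z-1)(W-1))^{-1/2}$. The coefficients of $\mu$ in $\int V\,ds$ and in $M$, computed along this orbit, are
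\begin{align*}
L(\psi,G)&=\int_{\mathbb R}\Big(K-1-\frac1{2Z}-\frac1{2W}\Big)d\tau,\\
m(\psi,G)&=-\int_{\mathbb R}\frac{z_+^2}{4Z}\Big(\frac K{Z-1}-\frac{3K}{W-1}-\frac1Z+\frac3W\Big)d\tau .
\end{align*}
The formula for $\bar m$ is obtained by exchanging $Z$ with $W$ and $z_+$ with $z_-$. By reflection, $L$ is even in $\psi$ and $m(-\psi)=\bar m(\psi)$.

The terms without $K$ have double poles at $z_\pm=0$. Their residues vanish, because $dT/d\tau=0$ there. So the contour may be moved across these poles. In particular, a small detour around $\tau=0$ extends $L$, $\partial_GL$ and $m$ continuously to $G=0$. All three are analytic in $\psi$ on each arc.

We do not evaluate these integrals. We continue them to $\lambda=\infty$, as Duistermaat and van der Kallen \cite{DK} do for constant terms of Laurent polynomials. There the attraction of Jupiter, represented by $K$, turns out to be negligible compared with the effect of the motion of the Sun. The latter is measured by
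\[
J_k(G)=\int z_-^{-2}e^{-ikT}d\tau .
\]

\begin{Lm}\label{growth}
Fix $G\in\mathbb R$ and an arc. The arc contains a point $\psi_0$ such that $L,\partial_GL,m,\bar m$ continue analytically along the ray $\lambda=e^{i\psi_0+\ell}$, $\ell\ge0$. For some $C$, as $\ell\to\infty$,
\[
L=-J_1\lambda+O(\ell^C),\qquad \partial_GL=-J_1'\lambda+O(\ell^C),\qquad m+\bar m=J_2\lambda^2+O(\ell^C|\lambda|).
\]
\end{Lm}

\begin{proof}
\emph{Continuation.} At a multiple zero $\tau$ of $(Z-1)(W-1)$ we have $z_\pm r=2$ or $r^2=1$. This happens for finitely many $\lambda$, and we choose the ray to avoid them. While $\ell$ is bounded, the zeros move with bounded speed. They meet neither each other nor the far ends of the real axis, where $|Z|,|W|>2$. We continue the integrals by dragging the contour with the zeros, using a bounded vector field supported in small discs around them.

\emph{The contour for large $\ell$.} Fix a large $b$ and let $\Omega=\{|A_-|>b\}$. The entire function $A_-$ has finitely many critical values, and $0$ is its only finite asymptotic value. So $Y=\log A_-$ maps each component of $\Omega$ conformally onto $\Re Y>\log b$. There $|\tau|\asymp|Y|^{1/3}$, $|r|$ is large, and $\omega(Y)=\log r^2$ satisfies $\omega'=O(|Y|^{-1})$, $\omega''=O(|Y|^{-2})$. Let $\Omega_0$ be the component of $\{|A_+|<1/b\}$ around $z_+=0$. It is a small disc, disjoint from $\Omega$, with coordinate $\sqrt{A_+}$. Since $ZW=r^2$, there is $\ell_0$ such that
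\begin{equation}\label{outside}
|Z|\ge2,\qquad |W|\le1/2
\end{equation}
outside $\Omega\cup\Omega_0$ for $\ell\ge\ell_0$.

At $\ell=\ell_0$, we may assume that the contour avoids $z_\pm=0$ and crosses $\partial\Omega\cup\partial\Omega_0$ finitely many times. For $\ell>\ell_0$, keep its pieces outside $\Omega\cup\Omega_0$ fixed. In $\Omega_0$, contract them radially so that $Z$ stays constant. In $\Omega$, move them by
\[
\frac{dY}{d\ell}=1+\chi(Z)\frac{\omega'}{1-\omega'},
\]
where $\chi$ is a smooth cutoff, equal to $1$ for $|Z-1|\le1/4$ and to $0$ for $|Z-1|\ge1/2$. Along this flow,
\[
\frac{d\log Z}{d\ell}=(1-\chi)\omega',\qquad \frac{d\log W}{d\ell}=\frac{\chi\omega'}{1-\omega'} .
\]
Thus $Z$ is constant when it is near $1$. So is $W$, since $|Z|$ is then large. Reconnect the pieces by the trajectories of their end points. These are radial segments in $\Omega_0$ and horizontal segments in the coordinate $Y$, and \eqref{outside} holds on them. On the resulting contours, $|Z-1|$ and $|W-1|$ are bounded below, so they give the analytic continuation.

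\emph{Estimates.} Cut off two tails which at $\ell_0$ are far ends of the real axis. A point of a tail, starting from $Y_0$, moves horizontally with $|W|\asymp|Y_0|^{2/3}$ and $|Z|\ge c|W|$. There the integrands of $L$ and $\partial_GL$ are $O(|\tau||W|^{-2})$, and those of $m,\bar m$ are $O(|\tau|^2|W|^{-3})$. Since $|d\tau|\asymp|\tau|^{-2}|dY|$, the tails contribute $O(1)$.

Along the flow $\Re Y\ge c\ell$, and the derivative of the vector field is $O(1/\ell)$. Hence the remaining part of the contour has length $O(\ell^C)$, and $\tau$ and $1/Z$ are $O(\ell^C)$ on it. Also $z_-^2/(2W)=\lambda e^{-iT}$ is $O(\ell^C|\lambda|)$: use the first expression in $\Omega$ and the second elsewhere. As $K/r$, $Z/(Z-1)$ and $W/(W-1)$ are bounded, $K$ and $\partial_GK$ are $O(\ell^C)$. So all terms containing $K$ fit into the stated errors.

The other terms can be integrated along any path with the same ends. Use a fixed real segment, with the detour if $G=0$, followed by the horizontal trajectories of its ends. On this path they contribute $O(\ell^C)$, except for
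\[
-\frac1{2W}=-\lambda z_-^{-2}e^{-iT},\qquad\text{its $G$-derivative,}\qquad\text{and}\quad \frac{z_-^2}{4W^2}=\lambda^2z_-^{-2}e^{-2iT}.
\]
For these three, prolong both trajectories to $\Re Y=+\infty$. This costs $O(\ell^C)$, since $1/W$ is bounded at the ends and decays exponentially beyond them. By Cauchy's theorem, the complete integrals are $-J_1\lambda$, $-J_1'\lambda$ and $J_2\lambda^2$.
\end{proof}

\begin{Lm}\label{arc}
For each $G\in\mathbb R$ there is an arc on which $\partial_\psi L<0$, $\partial_\psi^2L\ne0$, $\partial_GL\ne0$, and $\Re m/\partial_GL$ is not constant.
\end{Lm}

\begin{proof}
By Lemma \ref{airy}, $J_1$ and $J_2$ are positive. So Lemma \ref{growth} shows that on no arc is $L$ affine in $\psi$, or $\Re m$ a constant multiple of $\partial_GL$. By analyticity and the symmetry $\psi\mapsto-\psi$, it remains to find an arc with $\partial_GL\not\equiv0$. If $G\le0$ or $G\ge1$, then $J_1'\ne0$ and any arc will do.

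Let $0<G<1$. The collisions occur at $\pm(\tau_c,\psi_c)$, where
\[
\tau_c=\sqrt{2-G^2},\qquad \psi_c=T(\tau_c)-2\arctan\frac{\tau_c}G\in(-\pi,0),\qquad \frac{d\psi_c}{dG}=\frac{2+G-G^3}{\tau_c}>0 .
\]
Near $(\tau_c,\psi_c)$ we have $|x-1|\asymp|\tau-\tau_c|+|\psi-\psi_c|$. The $G$-derivative of $x$ at fixed $\tau-\tau_c$ and $\psi-\psi_c$ is $O(|x-1|)$. Hence, as $\psi\to\psi_c$,
\[
L\to+\infty,\qquad \partial_GL+\frac{d\psi_c}{dG}\partial_\psi L=O\big(\big|\log|\psi-\psi_c|\big|\big).
\]
If $\partial_GL$ vanished identically, the second relation would make $L$ bounded.
\end{proof}

\subsection{Proof of Proposition \ref{small}}
It suffices to show that every sequence $(\mu,h)\to(0,-G)$ with $\mu>0$ has a subsequence of nondegenerate pairs. We work on the arc of Lemma \ref{arc}, and first assume $G\neq0$.

\emph{One passage.} Parametrize $W^u$ by the phase $\psi$ of the Kepler parabola which enters $\Sigma^-$ at the same angle. This orbit reaches $\Sigma^+$ at an angle $\ph_0=\psi+\mathrm{const}+O(\mu)$. Integrating $d\Theta/ds=V_\ph$ along $W^u$ and $W^s$, we find that their values of $\Theta$ at this angle differ by $\mu\partial_\psi L+o(\mu)$. So $W^u$ meets $\Sigma^+$ in a graph
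\begin{equation}\label{split}
v=S(\ph_0)=\mu\big(c\,\partial_\psi L+o(1)\big),\qquad c>0 .
\end{equation}
The error is small in $C^1$, because $S$ is smooth in $(\ph_0,h,\mu)$ and vanishes for $\mu=0$. By reflection, $W^s$ meets $\Sigma^-$ in the graph $v=-S(-\ph_1)$.

\emph{Two passages.} We join these graphs by an excursion. For $\mu=0$, Kepler's third law gives $v_0=-v_1\sim-c'N^{-2/3}$ with $c'>0$, and the derivatives in $\ph_0,\ph_1$ are $O(N^{-5/3})$. By Lemma \ref{exc}(b), $\partial_\mu v_0$ and $\partial_\mu v_1$ tend to zero in $C^1$ as $N\to\infty$. Given $\psi_*$ in the arc, we can therefore choose $N\asymp\mu^{-3/2}$ so that both $v_0$ and $-v_1$ equal $\mu c\,\partial_\psi L(\psi_*)+o(\mu)$ in $C^1$. Homoclinic orbits are given by the solutions of
\[
v_0(\ph_0,\ph_1)=S(\ph_0),\qquad v_1(\ph_0,\ph_1)=-S(-\ph_1).
\]
For $\ph_1=-\ph_0$ the excursion is symmetric, and the two equations coincide. Since $\partial_\psi^2L(\psi_*)\ne0$, there is such a solution with $\psi\to\psi_*$. The Jacobian matrix of the system, divided by $\mu$, tends to an invertible diagonal matrix. So the homoclinic orbit is transversal. Its two passages tend to the parabolas with phases $\psi_*$ and $-\psi_*$.

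The argument of perihelion $\varpi$ of the asteroid tends to $\alpha_\pm+\pi$ at the two ends, so $\Delta$ is its total increment. The Kepler energy, the time of perihelion, $\Theta$ and $\varpi$ are canonical elements, and in them $d\varpi/ds=-\partial_\Theta V$. For $r\ge R$, both $d\varpi/ds$ and $U_1$ are $O(\mu r^{-3})$, by \eqref{gauss} and \eqref{U1}. Lemma \ref{exc}(c) lets us pass to the limit:
\begin{equation}\label{limits}
\Delta/\mu\to-2\partial_GL(\psi_*),\qquad M/\mu\to m(\psi_*)+m(-\psi_*)=2\Re m(\psi_*).
\end{equation}
Two phases $\psi_*$ with different values of $\Re m/\partial_GL$ now give \eqref{ND}.

\emph{The case $G=0$.} The limiting parabolas hit the Sun. After the Levi-Civita regularization, the passage from $\Sigma^-$ to $\Sigma^+$ and its duration are analytic in the initial point, $h$ and $\mu$. So is $\int e^{is}U_1ds$ over the passage. Indeed, $U_\ph=d\Theta/ds$ and $rU_r=\frac12d^2(r^2)/ds^2-|p|^2$. By \eqref{U1}, the integral equals, up to boundary terms,
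\[
\int e^{is}\big(U-|p|^2-r^2/2+2\Theta\big)ds ,
\]
which is regular in the Levi-Civita variables. The increments of the Kepler elements and this integral vanish for $\mu=0$, so their quotients by $\mu$ are analytic too. Hence \eqref{split} and \eqref{limits} extend to $G=0$ by continuity.

It remains to avoid an actual collision. On $W^u$, the angular momentum about the Sun at the perihelion is $-h+\mu j(\psi)+o(\mu)$. To first order, the torque about the Sun is $\mu\partial_\ph(|x-1|^{-1}-\Re x)$. So, up to a function analytic on the whole circle, $j$ is the $\psi$-derivative of $\int|x-1|^{-1}ds$ over the incoming half of the passage. This integral is analytic except at one phase, where it tends to infinity. Thus $j$ is not constant on any arc. Pass to a subsequence on which $h/\mu$ has a limit in $[-\infty,\infty]$, and choose both phases $\psi_*$ so that $j(\psi_*)$ differs from this limit. The first passage is then collision-free, and by symmetry so is the second. \qed

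\section{Verification of nondegeneracy for large $|h|$}\label{s:large}

\begin{Prop}\label{large}
For each $\mu\in(0,1/2]$ there is $h_*(\mu)$ such that $(\mu,h)$ is nondegenerate for $|h|>h_*(\mu)$. One can take $h_*$ constant on $(0,1/4]$.
\end{Prop}

The splitting is now exponentially small. For $h\to-\infty$ it was computed by Guardia, Mart\'in and Seara \cite{GMS}, and the two channels were compared in \cite{GPS}. We need both signs of $h$ and uniformity as $\mu\to0$. We use Lazutkin's method of estimates in a complex strip (see \cite{GL}), with $-\ph$ as the time. In this section $G=-h$, $\g=|G|\to\infty$, $\beta=\g^{-1}\log\g$, and all upper bounds are uniform in $\mu$.

\subsection{The invariant manifolds in a complex strip}
Write $r_0(\tau)$ for the function $r$ in \eqref{parab}, and put
\[
\varrho=|r_0|,\qquad\theta_0=2\arctan(\tau/G),\qquad w=T-\theta_0 .
\]
The inverse function $\tau(T)$ is holomorphic off the two rays $\pm i[\g^3/3,\infty)$. Let $D$ be the distance from $T$ to the points $\pm i\g^3/3$. By scaling,
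\[
\varrho\asymp(\g D)^{1/2}+D^{2/3},\qquad |\tau|+\g\asymp\varrho^2/D,\qquad dw/dT=1-G/r_0^2=1+O(1/D).
\]
Fix a large $D_0$. Then $T\mapsto w$ is bi-Lipschitz on $|\Im T|<\g^3/3-D_0/2+|\Re T|$. Let $i\rho$ be the image of $i(\g^3/3-D_0)$. We have
\begin{equation}\label{rho}
e^{-\rho}\asymp\g^{\frac32\sgn G}e^{-\g^3/3}.
\end{equation}
The function $\tau(w)$ is holomorphic on the strip $|\Im w|\le\rho$ and on discs of radius $cD$ about its points. In the strip, $D\asymp1+\operatorname{dist}(w,\{\pm i\rho\})$.

On the level $H_0=h$ we use the coordinates $\ph$, $w=w(\tau)$ with $\tau=ry$, and $\cE=|p|^2/2-1/r$. The variables $r,\Theta$ are recovered from
\[
\Theta=G+\cE-V,\qquad \tau^2+\Theta^2=2r+2\cE r^2 .
\]
For complex $w$ as above, $|\Im\ph|\le1$ and $|\cE|\le c/\varrho$, these give $r=r_0(1+O(\zeta))$, where $\zeta=\varrho|\cE|+\nu\varrho^{-2}$. The equations of motion are
\[
\frac{d\tau}{ds}=2\cE+\frac1r+rV_r,\qquad \frac{d\cE}{ds}=\frac{\tau V_r}r+\frac{\Theta V_\ph}{r^2},\qquad \frac{d\theta}{ds}=\frac\Theta{r^2}=\frac{d\ph}{ds}+1 .
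\]
Put $g=\theta-\theta_0$, and let a prime denote $-d/d\ph$. We obtain
\[
w'=1+\cW,\qquad \cE'=\cP,\qquad g'=\cG,\qquad -e^{is}U_1s'=e^{ig}\cN,
\]
where $\cW,\cP,\cG,\cN$ are holomorphic functions of $(w,\cE,\ph)$. Let $\cP^0,\cN^0$ be their expressions with $r=r_0$ and $\Theta=G$. Since $|e^{i\theta_0}|=|z_+/z_-|\le C\varrho^3/D^2$, substitution gives
\begin{equation}\label{sizes}
\begin{gathered}
\cW=O(\zeta),\qquad\cG=O(\g\varrho^{-2}\zeta),\qquad \cP^0=O(\nu\varrho^{-3}D^{-1}),\qquad\cN^0=O(\nu D^{-2}),\\
\cP-\cP^0=O(\nu\varrho^{-3}D^{-1}\zeta),\qquad \cN-\cN^0=O(\nu D^{-2}\zeta).
\end{gathered}
\end{equation}
By Cauchy's estimates, $\partial_w$ divides these bounds by $D$, and $\partial_\cE$ replaces $\zeta$ by $\varrho$.

Let $\cL=\partial_u-\partial_\ph$ and $\cL^{-1}f=\int_0^\infty f(u-t,\ph+t)\,dt$. On $\Re u\le2$, $|\Im u|\le\rho$, $|\Im\ph|\le1$ we solve
\[
w^u=u+\cL^{-1}\cW,\qquad\cE^u=\cL^{-1}\cP,
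\]
and then put $g^u=\cL^{-1}\cG$ and $M^u=\cL^{-1}(e^{ig^u}\cN)$. Here $D(u-t)\asymp D(u)+t$. Hence $\cL^{-1}\varrho^{-2}=O(\beta)$ and $\cL^{-1}(\varrho^{-3}D^{-1})=O(\varrho^{-3})$. With respect to the norms $\sup|w-u|$ and $\sup\varrho^3|\cE|$, the right sides have Lipschitz matrix
$O\left(\begin{smallmatrix}1/\g&\beta\\1&1/\g\end{smallmatrix}\right)$.
They form a contraction when the first norm is weighted by $\beta^{-1/2}$. The solution satisfies
\begin{equation}\label{sol}
\begin{gathered}
w^u-u=O(\nu\beta),\qquad\cE^u=O(\nu\varrho^{-3}),\qquad g^u=O(\nu\g^{-1}D^{-1}),\\
\cE^u-\cL^{-1}\cP^0=O(\nu\beta\varrho^{-3}),\qquad M^u-\cL^{-1}\cN^0=O(\nu\beta D^{-2}).
\end{gathered}
\end{equation}
For real $(u,\ph)$ it parametrizes $W^u$. Translate $u$ by a real number $O(\nu\beta)$ so that $w^u(0,0)=0$. Then \eqref{sol} still holds for $\Re u\le1$. The reflection
\[
(w^s,\cE^s,g^s)(u,\ph)=(-w^u,\cE^u,-g^u)(-u,-\ph)
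\]
parametrizes $W^s$. Define $M^s$ by integrating from $+\infty$; the same estimates hold. On a homoclinic orbit, $\Delta=g^u-g^s$ and $M=M^u-e^{i\Delta}M^s$.

The orbits of $W^u$ through $w=0$, $\ph=0$ and through $w=0$, $\ph=\pi$ are symmetric, hence homoclinic. We number them $1$ and $2$. For $|u|\le1$ we have $D\asymp\g^3$, and
\begin{equation}\label{real}
g^{u,s}=O(\nu\g^{-4}),\qquad M^{u,s}=O(\nu\g^{-5}).
\end{equation}
To see the second bound, note that the $r^{-3}$ term of \eqref{U1} gives a part of $\cN^0$ with zero mean in $\ph$. After one integration by parts, it contributes $O(\nu D^{-2})$. The rest of $\cN^0$ is $O(\nu D^{-2}\varrho^{-1})$. By \eqref{real} and \eqref{prec},
\begin{equation}\label{first}
M_1=O(\nu\g^{-5}),\qquad|\Delta_1|\asymp\nu\g^{-4}.
\end{equation}

\subsection{The difference between the manifolds}
We work on the segment $u=it$, $|t|\le\rho$, with the weight $E=e^{|t|-\rho}$. For $f=\sum f_k(u)e^{ik\ph}$ let $\|f\|=\sum(1+|k|)|f_k|$. This is an algebra norm, bounded by a constant times the supremum over $|\Im\ph|\le1$.

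\begin{Lm}\label{fourier}
Let $\gamma\ne-1$. Suppose that $f(0,0)=0$, that $\|f\|\le1$ at $t=\pm\rho$, and that $\|\cL f\|\le ED^\gamma$. Then $\|f\|\le CED^{\max(\gamma+1,0)}$. If $f$ is $\pi$-periodic in $\ph$, the same holds with $E^2$ in place of $E$.
\end{Lm}

\begin{proof}
We have $df_k/dt+kf_k=i(\cL f)_k$. Integrate from $-\rho$ for $k>0$. These modes have total norm at most
\[
e^{-t-\rho}+\int_{-\rho}^te^{t'-t}E(t')D(t')^\gamma dt'\le CED^{\max(\gamma+1,0)},
\]
because $D\asymp1+\rho-|t|$. For $k<0$, integrate from $\rho$. For $k=0$, integrate from $0$ and use $f_0(0)=-\sum_{k\ne0}f_k(0)$. In the $\pi$-periodic case all nonzero modes have $|k|\ge2$.
\end{proof}

The four functions
\[
[w]=w^u-w^s,\quad[\cE]=\cE^u-\cE^s,\quad[g]=g^u-g^s-\Delta_1,\quad[M]=M^u-e^{i\Delta_1}M^s-M_1
\]
vanish at $(0,0)$. On the segment $\varrho\asymp(\g D)^{1/2}$, so \eqref{sizes} and \eqref{sol} give
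\begin{align*}
\cL[w]&=O(\g^{-1}D^{-2})[w]+O(\g^{1/2}D^{1/2})[\cE],\\
\cL[\cE]&=O(\g^{-3/2}D^{-7/2})[w]+O(\g^{-1}D^{-2})[\cE],\\
\cL[g]&=O(\g^{-1}D^{-3})[w]+O(\g^{1/2}D^{-1/2})[\cE],\\
\cL[M]&=O(D^{-3})[w]+O(\g^{1/2}D^{-3/2})[\cE]+O(D^{-2})[g].
\end{align*}
Let $X_1=\sup\|[w]\|/(ED^{3/2})$ and $X_2=\sup\|[\cE]\|/E$. Lemma \ref{fourier}, with boundary values from \eqref{sol}, yields
\[
X_1\le C(\nu\beta+\g^{-1}X_1+\g^{1/2}X_2),\qquad X_2\le C(\nu\g^{-3/2}+\g^{-3/2}X_1+\g^{-1}X_2).
\]
Hence $X_1=O(\nu\beta)$ and $X_2=O(\nu\g^{-3/2})$. The third equation then gives $\|[g]\|=O(\nu\g^{-1}ED^{1/2})$. It follows that
\[
\|\cL[\cE]\|=O(\nu\beta\g^{-3/2}ED^{-2}),\qquad\|\cL[M]\|=O(\nu\beta ED^{-3/2}).
\]
Let $F(\psi)$ and $\cM(\psi)$ be the integrals of $\cP^0(w,\psi-w)$ and $\cN^0(w,\psi-w)$ over the line $\Im w=\Im\psi$. As functions of $\psi=u+\ph$ they are annihilated by $\cL$. Moreover $F=\int V_\ph\,dT$, and $F$ is odd. Apply Lemma \ref{fourier} to $[\cE]-F$ and $[M]-\cM+\cM(0)$, using the second line of \eqref{sol}. At $u=0$ we obtain, in the norm $\|\cdot\|$,
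\begin{equation}\label{diff}
\begin{aligned}
[\cE]&=F+O(\nu\beta\g^{-3/2}e^{-\rho}),&\qquad[w]&=O(\g^4e^{-\rho}),\\
[M]&=\cM-\cM(0)+O(\nu\beta e^{-\rho}),&[g]&=O(\nu\g^{1/2}e^{-\rho}).
\end{aligned}
\end{equation}

\subsection{Proof of Proposition \ref{large}}
To estimate the Fourier coefficients of $F$ and $\cM$, move the contour to $\Im w=\pm\rho$. The modes $|k|\ge2$ contribute $O(\nu e^{-2\rho})$ in total. For $|k|=1$ use \eqref{V} and \eqref{U1}. In the notation of Lemma \ref{airy},
\begin{align*}
F_1&=\tfrac32i\nu(1-2\mu)J_1(2,4)+O(\nu\g^{-5/2}e^{-\rho}),\\
\cM_1+\cM_{-1}&=9\nu J_1(0,4)+2\nu J_1(2,2)+O(\nu\g^{-1/2}e^{-\rho}).
\end{align*}
By that lemma and \eqref{rho}, $|J_1(2,4)|\asymp\g^{-2}e^{-\rho}$ for both signs of $G$. Of the two integrals in the second line, one has size $e^{-\rho}$ and the other $\g^{-3}e^{-\rho}$. So, for $\mu$ bounded away from $1/2$,
\begin{equation}\label{lower}
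|F'(0)|\asymp|F'(\pi)|\asymp\nu\g^{-2}e^{-\rho},\qquad|\cM(\pi)-\cM(0)|\asymp\nu e^{-\rho}.
\end{equation}
By \eqref{diff}, $2\partial_\ph\cE^u(0,0)=\partial_\ph[\cE](0,0)\ne0$.

For $\mu=1/2$, the estimate of $\cM$ in \eqref{lower} is unchanged. The functions $[w]$ and $[\cE]$ are then $\pi$-periodic, so we may use $E^2$ for them and get $[\cE]=F+O(\beta\g^{-3/2}e^{-2\rho})$. The leading coefficient is $F_2=3i\nu J_2(0,4)+O(\g^{-2}e^{-2\rho})$, of size $\g^{-3/2}e^{-2\rho}$. Again $\partial_\ph\cE^u(0,0)\neq0$.

At $w=\ph=0$ we have $\cP=0$, so $\partial_u\cE^u=\partial_\ph\cE^u$ there. In the coordinates $(\ph,\cE)$, the curve $W^u\cap\{w=0\}$ therefore has slope $\partial_\ph\cE^u\,\cL w^u/\partial_uw^u\ne0$. Its reflection has the opposite slope. Thus orbit $1$ is transversal. The same argument, with the origin of $\ph$ moved to $\pi$, applies to orbit $2$.

Orbit $2$ passes through the point $(u_2,\pi)$ at which $w^u=0$. Since $2w^u(0,\pi)=[w](0,\pi)$, we have $u_2=O(\g^4e^{-\rho})$. By \eqref{real}, Cauchy's estimates, \eqref{diff} and \eqref{lower},
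\[
\Delta_2-\Delta_1=O(\nu\g^{1/2}e^{-\rho}),\qquad|M_2-M_1|\asymp\nu e^{-\rho}.
\]
Finally,
\[
M_2(e^{i\Delta_1}-1)-M_1(e^{i\Delta_2}-1)=(M_2-M_1)(e^{i\Delta_1}-1)-M_1(e^{i\Delta_2}-e^{i\Delta_1}).
\]
By \eqref{first}, the first term on the right has size $\nu^2\g^{-4}e^{-\rho}$, and the second is $O(\nu^2\g^{-9/2}e^{-\rho})$. This proves \eqref{ND}. \qed

\begin{proof}[Proof of Theorem \ref{T2}]
Let $h_*$ be the constant of Proposition \ref{large} for $\mu\le1/4$. Apply Proposition \ref{small} to $[-h_*,h_*]$, and let $\mu_0\le1/4$ be the resulting bound. For $\mu<\mu_0$ every energy is nondegenerate. So in both cases (i) and (ii), Proposition \ref{mech} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
The function $H_{A,rot}$ of \cite{X} is the Hamiltonian in the frame which is centered at the S-J-P center of mass and turns with $\xi$. Since $a\to1$, $\ev\to0$ and $\delta(|Q|+|\dot Q|)\to0$, it tends to $H_0$ in $C^1$ on compact collision-free sets, uniformly in time. Apply Theorem \ref{T2} with $I=[h_--1,h_++1]$, $h_0=h_-$ and $h_1=h_++1$. In its proof, a $C^1$-small change puts the initial curve in the level $H_{A,rot}|_{t=0}=h_-$. By continuity, the resulting orbit meets $H_{A,rot}=h_+$. Lemma \ref{forced} gives $\sigma\asymp\delta\eps^{1/3}$, and both bounds on the time follow.
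\end{proof}

\appendix
\section{Formulas for the two-body problem}

\subsection{The eccentricity vector}
Consider $\ddot q=-q/r^3+f$, where $q=re^{i\theta}$, with angular momentum $\Theta$. Its eccentricity vector $\ev=-i\Theta\dot q-q/r$ satisfies
\begin{equation}\label{gauss}
\dot\ev=-i\big(\Im(\bar qf)\,\dot q+\Theta f\big).
\end{equation}
On a Kepler orbit, $\Theta^2/r=1+\Re(\bar\ev e^{i\theta})$ and $dt=r^2d\theta/\Theta$. So, over one revolution of an ellipse or over a whole parabola,
\begin{equation}\label{conic}
\int q\,r^{-5}dt=2\pi\ev\,|\Theta|^{-5}.
\end{equation}

Now let $f=\nabla(U(q,\xi)-1/r)$, where $|\xi|$ and the angular velocity of $\xi$ tend to $1$. Let $|\Theta|\to\infty$, and suppose that the orbit tends to an ellipse or a parabola after lengths are divided by $\Theta^2$ and time by $|\Theta|^3$. Insert \eqref{V} in \eqref{gauss}. The terms of order $r^{-4}$ are negligible, and the term with $\cos2\ph$ averages out by the Riemann--Lebesgue lemma. On a parabola, the tails are dominated by the integrable function $r^{-3}$. What remains is $f=-\frac34\nu qr^{-5}$. By \eqref{conic}, the increment of $\ev$ per revolution is
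\begin{equation}\label{prec}
\nu\Theta^{-4}\big(\tfrac32\pi i\sgn(\Theta)\,\ev+o(1)\big).
\end{equation}

\subsection{Integrals along a parabola}
With the notation \eqref{parab}, let
$J_k(a,b)=\int z_+^{-a}z_-^{-b}e^{-ikT}d\tau$, so that $J_k=J_k(0,2)$.

\begin{Lm}\label{airy}
Fix integers $k\ge1$ and $a,b\ge0$ with $a+b\ge2$.

{\rm(a)} $J_k>0$ for all real $G$, and $J_1'\ne0$ if $G\le0$ or $G\ge1$.

{\rm(b)} As $|G|\to\infty$, we have $|J_k(a,b)|\asymp|G|^{(j-1)/2-j'}e^{-k|G|^3/3}$. Here $(j,j')=(b,a)$ if $G>0$, and $(j,j')=(a,b)$ if $G<0$.
\end{Lm}

\begin{proof}
(a) Put $c_k=(k/2)^{1/3}$. Integration by parts and Airy's integral give
\[
J_k=\frac k2\int z_+e^{-ikT}d\tau=2\pi c_kf(c_kG),\qquad f(t)=t\Ai(t^2)-\Ai'(t^2).
\]
For $X\ge0$ put $\omega=-\Ai'(X)/\Ai(X)>0$. The Airy equation gives $\Ai'^2-X\Ai^2=\int_X^\infty\Ai^2$. Hence $\omega>\sqrt X$, and $f>0$. It follows that $\Ai(X+u)\le\Ai(X)e^{-u\sqrt X}$ for $u\ge0$, so the same identity gives $\omega-\sqrt X\le1/(4X)$. With $X=t^2$,
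\[
f'(t)=\Ai(X)\big(1-2t^2(t+\omega)\big).
\]
This is positive for $t\le0$ and negative for $4t^3\ge1$.

(b) Integrate over $\tau=-i|G|+|G|^{-1/2}z$, $\Im z=1$. The factor with exponent $j$ vanishes at $z=0$, and
$-ikT=-k|G|^3/3-kz^2/2+O(|G|^{-3/2}z^3)$.
The modulus of $e^{-ikT}$ is Gaussian on this line. By dominated convergence, the claim reduces to the fact that $\int z^{-j}e^{-kz^2/2}dz$ has modulus $\pi(k/2)^{(j-1)/2}/\Gamma(\frac{j+1}2)\ne0$.
\end{proof}

\end{document}
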